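# Peakon resolution for the Serre–Green–Naghdi equations with critical surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** At Bond number $1/3$ the Serre–Green–Naghdi equations carry peaked solitary waves of elevation and of depression, travelling in both directions. We prove that every admissible weak solution of small energy converges in $H^1$, away from the sound lines $x=\pm t$, to a sum of such peakons. No sign condition, decay, smoothness or closeness to a solitary wave is assumed, and the solution may break and lose energy. In a first step we show that energy travelling at a non-sonic speed is preceded by an exponential front. In a second step we show that such a front ends up as a peakon. The appendix checks that the known global dissipative solutions are admissible.

## 1. Introduction

This paper describes the long time behavior of general solutions of a shallow water system which has peakons but no known integrable structure. The Serre–Green–Naghdi equations with surface tension read
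$$h_t+(hu)_x=0,\qquad (hu)_t+\Big(hu^2+\tfrac12 \mathrm g h^2+\tfrac13h^2(\partial_t+u\partial_x)^2h-\gamma_0\big(hh_{xx}-\tfrac12h_x^2\big)\Big)_x=0 .$$
Here $h$ is the depth, equal to $h_0$ at infinity, and $u$ is the mean horizontal velocity. We take the critical Bond number $\gamma_0/(\mathrm g h_0^2)=1/3$. After rescaling, the system has the nonlocal form
$$\begin{gathered}h_t+(hu)_x=0,\qquad u_t+uu_x+h^{-2}h_x+h^{-1}p_x=0,\\ p-h^3(h^{-1}p_x)_x=2h^3u_x^2-\tfrac32h_x^2+\tfrac12(h^2-1)-\log h .\end{gathered}\tag{1.1}$$
With $\eta=h-1$, smooth solutions conserve the energy
$$E=\tfrac12\int_{\mathbb R}\big(hu^2+h^3u_x^2+\eta^2+\eta_x^2\big)\,dx .$$

Linear waves travel at the sound speeds $\pm1$. Mitsotakis, Dutykh, Assylbekuly and Zhakebayev [14] found the peaked travelling waves $(\eta,u)=\varphi_c(x-ct)$, where
$$\varphi_c=\Big(\eta_c,\frac{c\,\eta_c}{1+\eta_c}\Big),\qquad \eta_c(x)=(c^2-1)e^{-|x|} .$$
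They are elevations for $|c|>1$ and depressions for $0<|c|<1$. Solitary waves of the system and their interactions were computed in [7]. Smooth solutions can break [11], and Guelmame [12] constructed global weak solutions for all data of small energy.

The Camassa–Holm equation [2] is the one-way reduction of systems of this type [4]. Its peakons are orbitally stable by Constantin and Strauss [5]. Molinet [15, 16] adapted the method of Martel and Merle [13] to prove asymptotic stability of peakons and antipeakon–peakon trains, under sign conditions on the momentum density. Smooth solitons are treated in [3]. The question behind these works is whether general solutions split into solitary waves. For Camassa–Holm, Eckhardt and Teschl [8] obtained such a splitting by inverse spectral theory, for solutions whose momentum is a bounded measure. The recent resolution theorem for Benjamin–Ono [9] also rests on integrability.

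System (1.1) has no known Lax pair, and it has no transported momentum density whose sign could be used. Waves run in both directions and exchange energy. We are not aware of any earlier result in the literature on the asymptotic behavior of its solutions, even near one peakon.

Our argument works from the outside in. We call *front* a point ahead of which the solution is close to the exponential flank of a peakon. A front exists as soon as some energy travels at a non-sonic speed. On the Camassa–Holm time scale, pressure from behind either raises the front or leaves it close to a peakon. The main difficulty is that the errors in this approximation are not integrable in time. Near a peakon we remove them by exact identities for (1.1), whose remainders are quadratic in the deviation from the peakon.

Several tools are classical. The moving weights come from [13, 15], the completion of squares from [5], and the use of energy as a coordinate from [1]. Tao [17] derived monotonicity by comparing the fluxes of two conservation laws, and the estimate of crossing waves is in the manner of Glimm [10].

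### 1.1. Statement of the results

A *weak solution* is a continuous distributional solution of (1.1) on $t\ge 0$ with $(\eta,u)\in L^\infty(\mathbb R_+;H^1)$ and $\inf h>0$. It is *admissible* if the energy balances of the two characteristic families hold up to measures of finite mass (Definition 2.1). This allows wave breaking, with or without loss of energy. Smooth solutions and peakons are admissible.

**Theorem 1.1.** *There exists $\varepsilon>0$ with the following property. Let $(h,u)$ be an admissible solution with $\sup_tE\le\varepsilon^2$. Then there are speeds $c_j\neq\pm1$, forming an empty, finite or countable family that can accumulate only at $\pm1$, and curves $x_j(t)$, with*
$$x_j(t)/t\to c_j,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j),$$
*such that $(\eta,u)(t,\cdot+x_j(t))\to\varphi_{c_j}$ in $H^1_{loc}$ and, for every $\beta>0$,*
$$\lim_{t\to+\infty}\Big\|(\eta,u)(t)-\sum_{||c_j|-1|\ge\beta}\varphi_{c_j}(\cdot-x_j(t))\Big\|_{H^1(\{\,||x|-t|>\beta t\,\})}=0 .$$

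We recall the existence theorem of [12]. For $H^1$ data of small energy there is a global weak solution whose energy does not exceed the initial energy and for which $u_x\pm h^{-3/2}h_x$ are locally bounded from above on $t>0$. Such solutions are admissible (Appendix A.1), which gives the following.

**Corollary 1.2.** *For all $H^1$ data of sufficiently small energy, the global dissipative solutions of [12] satisfy the conclusion of Theorem 1.1.*

**Remark 1.3.** The threshold $\varepsilon$ does not depend on $\beta$. Peakons of arbitrarily small height relative to $\varepsilon$ are therefore resolved, and their number is not bounded. We make no claim about what remains in the layers $||x|-t|=o(t)$, nor about large energies.

Section 2 introduces mass coordinates and estimates the pressure. Section 3 contains the monotonicity results and the exact identities. Section 4 constructs fronts and follows them on the Camassa–Holm time scale. Section 5 proves their convergence to peakons and the theorem.

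## 2. Global weak solutions

### 2.1. Mass coordinates

We use the variables $(t,m)$, where $dm=h\,dx-hu\,dt$. The energy bound gives $|\eta|+|u|\lesssim\varepsilon$. Fix a sign $\varsigma=\pm1$ and put
$$\theta=\eta/h,\quad \sigma=\varsigma\sqrt h,\quad D_\pm=\partial_t\pm\sigma\partial_m,\quad R=D_-h,\quad S=D_+h,$$
$$\omega=\eta-\log h,\quad \Pi=\log h+p,\quad Y=\Pi-\eta=p-\omega,\quad F=(Y-\eta^2/2)/h^2 .$$
Then (1.1) becomes
$$\theta_t+u_m=0,\qquad u_t+\Pi_m=0,\qquad p-h^4p_{mm}=\Sigma:=\tfrac h8(R^2+S^2)+\tfrac{7h}4RS+\tfrac12\eta^2+\omega. \tag{2.1}$$
It follows that
$$D_+R=F+\frac{R^2-S^2}{8h},\qquad D_-S=F+\frac{S^2-R^2}{8h}.\tag{2.2}$$

**Definition 2.1.** A weak solution is admissible if $R^2S$ and $RS^2$ are locally integrable for $t>0$ and
$$\begin{aligned}\partial_tR^2+\partial_m(\sigma R^2)&=2RF+\frac{R^2S-RS^2}{4h}-\mathfrak m_+,\\ \partial_tS^2-\partial_m(\sigma S^2)&=2SF-\frac{R^2S-RS^2}{4h}-\mathfrak m_-,\end{aligned}\tag{2.3}$$
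where $\mathfrak m_\pm$ are signed measures of finite total variation on $[1,\infty)\times\mathbb R$.

**Conventions.** The symbol $o(1)$ refers to $t\to\infty$ for the given solution. A time is *late* if it exceeds a threshold which may depend on the solution and on a positive lower bound for the heights $\delta$ under consideration. The measures $\mathfrak m_\pm$ contribute to each integrated identity below a term $o(1)$, uniformly in the length of the time interval, and we omit them. The product rules that we use are justified in Appendix A.2. The letter $\kappa$ denotes small positive constants.

The densities of energy and pseudo-momentum are
$$e=\tfrac12(u^2+h\theta^2+h_t^2+hh_m^2),\qquad \rho=\theta u-h_th_m,$$
and they satisfy
$$e_t+(h\rho+uY)_m=0,\qquad \rho_t+(e+\theta Y)_m=0.\tag{2.4}$$
The waves with speed near $-\varsigma$ are measured by
$$w=u-\sigma\theta,\qquad N=e-\sigma\rho=\tfrac12(w^2+S^2),\qquad w_m=-S/h^2-\theta h_m/(2\sigma).$$
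The waves with speed near $\varsigma$ are measured by the Riemann invariant $v=\frac u2-\frac1\sigma+\varsigma$. It satisfies
$$D_+v=-\tfrac12p_m,\quad v_m=-\frac R{2h^2},\quad \sigma-\varsigma=\frac v2+O(|w|+\theta^2),\quad e=v^2+v_m^2+\frac N2+O(\varepsilon e).\tag{2.5}$$

The equations are invariant under $(t,m)\mapsto(-t,-m)$. A bar denotes the image of a quantity under this symmetry, and we call it the *mirror* quantity.

### 2.2. The pressure

Set
$$g(m,m')=\exp\Big(-\Big|\int_m^{m'}h^{-2}\Big|\Big),\quad Gf(m)=\int_m^\infty g(m,\cdot)f,\quad \bar Gf(m)=\int_{-\infty}^m g(m,\cdot)f,\quad e^*=(G+\bar G)e .$$
Thus $(h^{-2}-\partial_m)Gf=f$. An integration by parts gives $\partial_t\int_m^{m'}h^{-2}=2\int_m^{m'}u_m/h=O(\varepsilon)$.

For the norm $\|f\|_q^2=\int_q^\infty g(q,\cdot)f^2$, the Young and Cauchy–Schwarz inequalities give
$$\|Gf\|_q\lesssim\|f\|_q,\quad \|G(f_1f_2)\|_q\lesssim\|f_1\|_{L^2(q,\infty)}\|f_2\|_q,\quad \|f-f(q)g(q,\cdot)\|_q\lesssim\|f+h^2f_m\|_q .\tag{2.6}$$
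Finally put
$$a=v+v_m,\qquad \bar a=v-v_m,\qquad A=\tfrac14\bar G\bar a^2,\qquad B=\tfrac14Ga^2 .$$

**Lemma 2.2.** *We have $|p|+|p_m|\lesssim e^*$ and $\int g(q,\cdot)(e^*)^2\lesssim\varepsilon^2e^*(q)$. If $e^*\lesssim Z$ and $(G+\bar G)N\lesssim\varepsilon Z$ at a point, then at this point*
$$p=A+B+\tfrac12v^2+O(\sqrt\varepsilon Z),\qquad p_m=B-A+O(\sqrt\varepsilon Z).\tag{2.7}$$

*Proof.* Let $d\zeta=h^{-2}dm$. The solution of $f=h^4f_{mm}$ that decays at $+\infty$ is $\exp(-\int\lambda\,d\zeta)$, where
$$\lambda_\zeta=\lambda^2-1+2\lambda h_\zeta/h .$$
A contraction argument gives $\|\lambda-1\|_{L^2\cap L^\infty}\lesssim\varepsilon$. Dividing the equation by $\lambda$ shows that the primitives of $\lambda-1$ are $O(\varepsilon)$. The mirror statement holds at $-\infty$. Hence the Green function of (2.1) is $(\frac12+O(\varepsilon))g$, and its derivative is $\mp(\frac12+O(\varepsilon))g$.

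This proves the first bound. It also gives (2.7), because
$$\Sigma=\tfrac12v_m^2+v^2+O(\varepsilon e+\sqrt{eN}),\qquad 4B=G(2v^2+v_m^2)-v^2+O(\varepsilon e^*),$$
with the mirror formula for $A$. For the second bound, integrate the square of $e^*(m)\lesssim\min\big(\varepsilon^2,\ e^*(q)/g(q,m)\big)$ against $g(q,m)$. ∎

## 3. Monotonicity results

### 3.1. Gaps

Let $\Omega(q,m)=\int_{-\infty}^mg(q,\cdot)h^{-2}$. By (2.4) and Lemma 2.2, for bounded $\lambda$ and $\dot q$,
$$\frac d{dt}\int\Omega(q,\cdot)(e-\lambda\rho)=\int g(q,\cdot)\big[\rho-\lambda e-\dot q\,(e-\lambda\rho)\big]+O(\varepsilon e^*(q)).\tag{3.1}$$
In the same way $|\frac d{dt}e^*(t,q(t))|\lesssim e^*$.

Suppose that $\dot q$ is constant and $||\dot q|-1|\ge\frac12$. The derivative of $\int\Omega(\rho-\dot qe)$ is then at least $\kappa e^*$. Hence $e^*(t,q(t))$ is integrable and tends to zero, and the integrals of $e$ and $\rho$ over $m>q(t)$ converge.

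For $\dot q=2$, the quantity $\int\Omega e$ is nonincreasing. For $|\dot q|\le\frac12$, we may integrate the bound on $\int e^*dt$ over the slopes. These two facts give
$$\int_{|m|>2t}e+\int_{|m|<t/2}e\longrightarrow0 .\tag{3.2}$$

We will move inward from these lines, and the next definition records what is needed at each stage. Put $\alpha=\theta+h_m$ and $\bar\alpha=\theta-h_m$.

**Definition 3.1.** A *gap* is a Lipschitz curve $\gamma(t)$ with the following properties.

1. $\dot\gamma\to\varsigma+\beta_\gamma$, where $0<\beta_\gamma\le1$ if $\varsigma=1$ and $0<\beta_\gamma\le\frac12$ if $\varsigma=-1$.
2. $e^*(t,\gamma(t))\to0$, and $\int_{m>\gamma}(e,\rho)$ converges to some $(E_\gamma,P_\gamma)$.
3. $(\bar G\bar\alpha^2)(t,\gamma(t))$ is integrable in time.

The line $\gamma=2t$ is a gap for $\varsigma=1$, and $\gamma=-t/2$ is a gap for $\varsigma=-1$. We now fix a gap and study the region $m\le\gamma(t)$, with $m\ge t/2$ if $\varsigma=1$. In this region set
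$$\Psi(t,q)=\int_q^\infty e-E_\gamma,\qquad Z(t,q)=\int_{m<\gamma}\Omega(q,\cdot)\,e+d(t).$$
Here $d(t)>0$ decreases to zero so slowly that $d^2$ dominates the $o(1)$ errors in the next proof. The function $Z$ is nonincreasing in $q$, its logarithm is Lipschitz in $q$, and $e^*+|\Psi|\lesssim Z$.

**Lemma 3.2.** *At late times the following hold.*

*(a) $(G+\bar G)N\lesssim\varepsilon Z$. In particular (2.7) holds.*

*(b) $\int_q^\gamma N\lesssim Z(q)^{1/2}\int_q^\gamma e+Z(q)^2$.*

*(c) Along a line of slope $\varsigma$, $Z$ changes by a bounded factor in time $1/\varepsilon$.*

*(d) Let $d\le\delta^2\lesssim\varepsilon^2$. If $\Psi\lesssim\delta^2$ on such a line during $[t-1/\varepsilon,t]$, and the line is far from $\gamma$, then $Z\lesssim\varepsilon\delta$ at its endpoint.*

*Proof.* The vertical line through $(t,q)$ meets $\gamma$ at a late time $t'$. This time is earlier than $t$ if $\varsigma=1$ and later if $\varsigma=-1$.

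(a) Take $\dot q=0$ and $\lambda=\varsigma(1+C\varepsilon)$ in (3.1). Then $\varsigma\int\Omega(e-\lambda\rho)$ is nonincreasing. At time $t'$ the integral equals $2(E_\gamma-\lambda P_\gamma)+o(1)$. Hence $\int_{m<\gamma}\Omega(e-\lambda\rho)\le o(1)$ at time $t$. Since $e-\lambda\rho=N+O(\varepsilon e)$, this gives (a).

(b) Write $Z=Z(t,q)$. The identity for $\int\Omega\rho$ gives $|\int_t^{t'}e^*|\lesssim Z$ on the vertical line. Therefore $e^*\lesssim Z$ and $|u|+|\theta|\lesssim\sqrt Z$ there. For $\lambda=\varsigma(1+C\sqrt Z)$, the flux of $\varsigma(e-\lambda\rho)$ is at most
$$-\sqrt h\,N+(\sqrt h-1-C\sqrt Z)e+C'\big(|w|+\sqrt Z(|u|+|\theta|)\big)|Y|\le C''Y^2 .$$
Its time integral is at most $CZ^2$. We conclude as in (a), using $e-\lambda\rho=N+O(\sqrt Z e)$ on $(q,\gamma)$.

(c) By (a), the right side of (3.1) with $\lambda=0$ and $\dot q=\varsigma$ is $O(\varepsilon Z)$.

(d) Let $\chi\ge0$ be a unit bump supported in $(1,2)$, and let $q$ be the line. By (a) and (2.5), $Z\lesssim A+\delta^2$ and $B\lesssim\delta^2$ on the support of $\chi(m-q)$. Hence (2.7) gives
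$$\frac d{dt}\int\chi(m-q)\,v\ge\kappa Z-C\delta^2 .\tag{3.3}$$
The integral on the left is $O(\delta)$. Integrate in time and use (c). ∎

### 3.2. Exact identities

For a function $c(t)$ put
$$D=\partial_t+c\partial_m,\quad \mu=c^2-h,\quad \ell=u-c\theta,\quad k=Dh,\quad \pi=\Pi-c^2\theta,$$
$$b=u-h_t,\quad z=\ell-k=b-c\alpha,\quad \Gamma=p_m+Y/h^2 .$$
On the peakon of speed $c$ we have $\ell=k=\pi=0$. Moreover $\alpha=0$ ahead of the crest, $\bar\alpha=0$ behind it, and $\mu=0$ at the crest.

From (2.1),
$$k=-h^2\ell_m,\quad D\ell=-\pi_m+2c\ell_m-\dot c\,\theta,\quad \alpha_t+b_m=0,\quad b_t+h\alpha_m=\alpha\theta-\tfrac12\alpha^2-\Gamma,\tag{3.4}$$
$$h^2\Gamma=\pi+h^2\pi_m+\mu\alpha=G\Big(\tfrac12\alpha^2-2hh_m\pi_m+\frac{2k(k-2ch_m)}h\Big).\tag{3.5}$$
The last equality is checked by applying $h^{-2}-\partial_m$. The same operator gives
$$Y-hh_m=G\big((u+h_t)_t+\tfrac12\alpha^2\big).$$

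Set $K=G(\ell+k)=h^2(\ell+j)$, so that $j=2h^{-2}G(hh_m\ell)$. Set also $K_0=G\bar\alpha$. We use
$$G(k/h^2-k_m)=k,\qquad G((u+h_t)_m)=-h_t,\qquad DK=G\big(D(\ell+k)+2kK/h^3\big).$$
With these relations the preceding formula becomes
$$\pi+\mu\alpha-2ck=DK+\dot cK_0+G\big(\tfrac12\alpha^2-2kK/h^3\big).\tag{3.6}$$
We also have $\theta K_0-2\omega=\theta\,G\big((1-2\omega/\eta^2)\alpha\big)$, where $1-2\omega/\eta^2=O(\theta)$.

For a constant $\lambda$, define
$$W=(c^2-2c\lambda)\omega+\tfrac12\eta^2+(c-\lambda)\theta K,$$
$$\mathcal F=\int_m^\infty(e-\lambda\rho)-W-\tfrac12h^2\ell^2,\qquad \mathcal F^\flat=\int_m^\infty(e-\lambda\rho)+\bar W-\tfrac12h^2\ell^2 .$$
The term $W$ is the content in $e-\lambda\rho$ of an exact exponential tail. Thus $\mathcal F$ subtracts a tail ahead of $m$, and $\mathcal F^\flat$ attaches one behind $m$.

**Lemma 3.3.** *We have*
$$\begin{aligned}D\mathcal F&=h^2\ell\Gamma-cz^2-\mu\alpha z+\tfrac12(c-\lambda)\big(\theta G\alpha^2+z^2-\mu\alpha^2\big)+\mathcal E,\\ -\mathcal F_m&=\tfrac12(z^2-\mu\alpha^2)+(c-\lambda)\alpha(c\alpha+z+j)+hh_m\ell^2,\end{aligned}\tag{3.7}$$
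$$\begin{aligned}D\mathcal F^\flat&=\ell(\pi+h^2\pi_m)-cz^2-\mu\bar\alpha k+\tfrac12(c-\lambda)\big(\theta\bar G\bar\alpha^2-\mu\bar\alpha^2\big)+\mathcal E^\flat,\\ -\mathcal F^\flat_m&=\tfrac12(z^2-\mu\bar\alpha^2)+(c-\lambda)\bar\alpha(c\bar\alpha+k+\bar K/h^2)+hh_m\ell^2,\end{aligned}\tag{3.8}$$
*where*
$$\mathcal E=-hk\ell^2-(c-\lambda)\big(kj+2\theta G(kK/h^3)\big)+\dot c\,\big[(c-\lambda)(\theta K_0-2\omega)-h^2\theta j\big],$$
$$\begin{aligned}\mathcal E^\flat={}&-hk\ell^2+(c-\lambda)\Big(\frac{\ell^2+k^2}2+\frac{k\bar K}{h^2}+2\theta\bar G\big(k\bar K/h^3\big)\Big)\\&+\dot c\,\big[\theta(h^2\ell+\bar K)-(c-\lambda)(\theta\bar K_0-2\omega)\big].\end{aligned}$$

*Proof.* By (2.4), the fluxes of $\rho$ and of $e-c\rho$ relative to the speed $c$ are
$$\theta(\pi+\mu\alpha)+\tfrac12(\ell^2+k^2-\mu\alpha^2)\qquad\text{and}\qquad \ell\pi-c(\ell^2+k^2)+\mu h_mk.\tag{3.9}$$
Insert (3.6) in the first one and subtract $DW$. The terms in $DK$ cancel. The coefficient of the term linear in $k$ is
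$$-\mu\theta+2c(c-\lambda)\theta-(c^2-2c\lambda)\theta-\eta=0 .$$
Next, (3.4) gives
$$\ell\pi-D(\tfrac12h^2\ell^2)=\ell(\pi+h^2\pi_m)+2c\ell k-hk\ell^2+h^2\dot c\,\theta\ell ,$$
and the first line of (3.7) follows. The second line uses $(\theta K)_m=\alpha K/h^2-\theta(\ell+k)$. For (3.8), take the mirror identities before subtracting $\frac12h^2\ell^2$. ∎

### 3.3. The region ahead of a curve

The next lemma says that a non-sonic curve overtakes the small waves in front of it.

**Lemma 3.4.** *Let $0<\beta<\beta_\gamma$ with $\beta\lesssim\varepsilon$, and let $t_0\to\infty$. Let $q$ be a curve on $t\le t_0$ with*
$$\varsigma+\beta\le\dot q\le\varsigma+C\varepsilon,\qquad q(t_0)\ge(\varsigma+\beta)t_0-O(1),\qquad \gamma(t_0)-q(t_0)\to\infty .$$
*Assume that $Z(t,q(t))\le Z_0\ll\beta^2$ at all late times at which $q$ is far behind $\gamma$. For $L\ge0$ put*
$$\phi=\frac{\chi(m-q(t))}{1+e^{-(m-x(t))/2}},\qquad x(t)=q(t_0)+L+(\varsigma+\tfrac\beta2)(t-t_0),$$
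*where $\chi$ increases from $0$ to $1$ on $[-3,-2]$. Let $t_1<t_0$ be the time at which $x$ meets $\gamma$. Then*
$$\int_{m<\gamma}\phi\,e\,(t_0)+\beta\int_{t_1}^{t_0}\!\!\int\phi_m\big(e+(e^*)^2\big)\lesssim\beta^{-2}Z_0^2e^{-L/2}+o(1).\tag{3.10}$$

*Proof.* We have $t_1\gtrsim\beta t_0$, so $t_1$ is late. On $[t_1,t_0]$,
$$x-q\ge L+\tfrac\beta2(t_0-t),\qquad \gamma-x\ge\tfrac\beta2(t-t_1).$$
The second inequality and Definition 3.1 show that all contributions of $m>\gamma$ to the fluxes add up to $o(1)$.

On $(q-3,\gamma)$ we have $|u|+|\theta|\lesssim\sqrt{Z_0}\ll\beta$. Put $\lambda=1-\varsigma$. The flux of $e-\lambda\rho$ relative to a speed $V\in[\varsigma+\frac\beta2,\varsigma+C\varepsilon]$ is
$$(\sigma-V)(e-\lambda\rho)-(\sigma+\lambda)N+(u-\lambda\theta)Y\le-\kappa\beta e+C\beta^{-1}(e^*)^2 .$$
Moreover,
$$(e^*)^2\lesssim Z_0^2e^{-(m-q)}+Z_0(G+\bar G)(e1_{(q,\gamma)}).$$
After integration against $\phi_m$, the last term is absorbed. The first one gives the right side of (3.10).

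At $t_1$, $\int\phi(e-\lambda\rho)=E_\gamma-\lambda P_\gamma+o(1)$. At $t_0$ we use $e-\lambda\rho\ge e-CN$. Lemma 3.2(b), integrated against $\phi_m$, gives
$$\int_{m<\gamma}\phi N\lesssim\sqrt{Z_0}\int_{m<\gamma}\phi e+Z_0^2e^{-L/2}+o(1),\tag{3.11}$$
which completes the proof. ∎

From now on we use absolute constants
$$1\gg r\gg\nu\gg\nu_1\gg\tau\gg\tau_1\gg1/T\gg\varepsilon,$$
each sufficiently small in terms of the preceding ones. Implicit constants may depend on $r$. We write $o_\tau$ for quantities that tend to zero with $\tau$.

We say that the solution has a *flank of height $\delta$* at $y$ if, with $\xi=m-y$,
$$\|v-\delta e^{-\xi}\|_{H^1(y,\gamma)}\le\nu\delta,\qquad Z:=Z(t,y)\lesssim\varepsilon\delta .$$
We normalize $y$ by $\int\chi(\xi)(v-\delta e^{-\xi})=0$, with $\chi$ as in (3.3). Then $\gamma-y\to\infty$ and $Z\simeq\delta^2+A(y)$. By Lemma 3.2(b), $\int_y^\gamma N\lesssim\varepsilon\delta^2$, and hence $|w|\lesssim\sqrt\varepsilon\,\delta$ on $(y,\gamma)$.

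Differentiating the normalization and using (2.5) and (2.7), we find
$$\dot y=\varsigma+\frac\delta2+(1+O(\nu))\frac{A(y)}{2\delta}+O(\nu\delta).\tag{3.12}$$
In particular $\dot y-\sigma\simeq Z/\delta$ on $(y+r/2,\gamma)$. The function $\mathfrak g(t)=g(y,\gamma)$ is integrable in time by Definition 3.1(3), because $\bar\alpha\approx2\theta$ on the flank.

Let $\zeta=\int_y^mh^{-2}$. Choose $\Theta$ with $\Theta=0$ for $\zeta\le r$, $\Theta(\infty)=1$, and $\Theta'=\varpi(\zeta)e^{-\zeta}$. We take $\varpi$ Lipschitz and positive for $\zeta>r$, with $\varpi'\ge n\varpi$ on $[r,L_1]$, and constant beyond $L_1$. The numbers $n$ and $L_1$ are large, depending on $r$. For $|c-\varsigma|\lesssim\delta$ define
$$\mathcal T_\lambda=\int\Theta(\zeta)_m\,\mathcal F\,dm-(E_\gamma-\lambda P_\gamma).$$
By (3.7),
$$\mathcal T_{1-\varsigma}=(2-\varsigma)\int_{m<\gamma}\Theta a^2+O(\sqrt\varepsilon\,\delta^2).\tag{3.13}$$

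**Lemma 3.5.** *Suppose that there is a flank of height $\delta$ on a late time interval, and put $\mathfrak n=\|\ell\|_y+\|k\|_y+\|\pi_m\|_y+|\dot c|$. Then*
$$\dot{\mathcal T}_{1-\varsigma}\le-\kappa\int\Theta'\Big(z^2+\frac Z\delta\alpha^2\Big)+C\delta\mathfrak n^2+C_\delta\mathfrak g,$$
$$\varsigma\dot{\mathcal T}_\varsigma\le-\kappa\int\Theta'z^2+C(Z+\mathfrak n)\int\Theta'\alpha^2+C\delta\mathfrak n^2+C_\delta\mathfrak g .$$

*Proof.* We have $\dot{\mathcal T}_\lambda=\int\Theta'h^{-2}(D\mathcal F+V\mathcal F_m)$ with $V=-h^2D\zeta$. Since
$$D\zeta=(c-\dot y)h(y)^{-2}+2\int_y^m\ell_m/h,$$
we get $V=\dot y-c+O(\sqrt\varepsilon Z/\delta)$ on $(y,\gamma)$. By (2.6), the region $m>\gamma$ costs $C_\delta\mathfrak g$ plus terms that can be absorbed. We therefore use only $\|e\|_{L^1(y,\gamma)}\lesssim\delta^2$.

Consider the local quadratic part of $D\mathcal F+V\mathcal F_m$. For $\lambda=1-\varsigma$ it is
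$$-\tfrac12z^2-(2-\varsigma)(\dot y-\sigma)\alpha^2,$$
up to a relative error $O(\sqrt\varepsilon)$. For $\lambda=\varsigma$, after multiplication by $\varsigma$, it is at most $-\frac12z^2+CZ\alpha^2$.

Next consider $\int\Theta'|f|\,G\alpha^2$ for $f=\theta$ or $f=\ell$.

- The part $\zeta\le L_1$ is at most $Cn^{-1}\sup_{\zeta\le L_1}|f|\int\Theta'\alpha^2$, by the growth of $\varpi$.
- For $\zeta\ge L_1$, split $f$ into $f(L_1)g$ and a remainder. By (2.6) this part is at most a constant times
$$|f(L_1)|\int\Theta'\alpha^2+\nu\delta\Big(\int\Theta'(f+h^2f_m)^2\Big)^{1/2}\Big(\int\Theta'\alpha^2\Big)^{1/2}.$$

Here $f+h^2f_m$ equals $\alpha$ or $z$. Moreover $|\theta(L_1)|\lesssim(e^{-L_1}+\nu)\delta$, and $|\ell|\lesssim\min(\sqrt\varepsilon\delta,\mathfrak n)$ for $\zeta\le L_1$. These terms are therefore absorbed or have the stated size.

By (2.6), $\|j\|_y\lesssim\delta\mathfrak n$ and $\|h^2\Gamma-\frac12G\alpha^2\|_y\lesssim\delta\mathfrak n$. Use these bounds, and the same splitting of $\theta$ in $\theta G(kK/h^3)$. All remaining terms are then bounded by $C\delta\mathfrak n^2$ plus a small fraction of the terms already present. ∎

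## 4. Properties of the fronts

**Definition 4.1.** A point $(t,m_0)$ is a *front of height $\delta$* if $v(t,m_0)=\delta>0$ and $Z(t,m_0)\le C_*\varepsilon\delta$. Its *defect* is $\delta^{-2}\int_{m_0}^\gamma a^2$. It is a *peak* if in addition
$$Z(m_0)\lesssim\delta^2,\qquad A(m_0)+B(m_0)\lesssim\tau_1\delta^2,\qquad \int_{\Psi\le1.5\delta^2,\ m<\gamma}N\lesssim\tau\delta^3 .$$

The absolute constant $C_*$ is a fixed large multiple of the constant in Lemma 3.2(d).

### 4.1. Existence of a front

**Proposition 4.2.** *If $\limsup\Psi(t,(\varsigma+\beta_0)t)>0$ for some $\beta_0>0$, then there is $\delta>0$ such that fronts of height at least $\delta/2$ and defect at most $\tau$ occur at arbitrarily late times.*

*Proof.* Fix $\beta<\min(\beta_0,\beta_\gamma,\varepsilon)$, and then take $\delta$ very small in terms of $\beta$. Let $X(t)$ be the rightmost point where $\Psi=\delta^2$. The function $X(t)-(\varsigma+\beta)t$ is unbounded above. Choose times $t_0\to\infty$ at which it is within $1$ of its past supremum, and set
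$$q(t)=X(t_0)+1+(\varsigma+\beta)(t-t_0).$$
In the past, $\Psi\le\delta^2$ to the right of $q$. Lemma 3.2(d) gives $Z(t,q)\lesssim\varepsilon\delta$, so Lemma 3.4 applies with $Z_0\simeq\varepsilon\delta$.

Take $L=0$, $c=\varsigma+\beta$ and $\lambda=1-\varsigma$, and differentiate $\int\phi_m\mathcal F$. As in Lemma 3.5, the quadratic terms are nonpositive for both speeds $\varsigma+\beta$ and $\varsigma+\beta/2$. Each cubic term contains an undifferentiated factor, which is $O(\sqrt\delta)$. By (3.5) these terms total at most
$$C\sqrt\delta\iint\phi_m\big(e+(e^*)^2\big)+o(1)\le C_\beta\delta^{5/2}.$$
At time $t_0$, (3.10) and (3.11) give
$$\int_{m<\gamma}\phi z^2\lesssim\int_{m<\gamma}\phi(N+\beta^2e)\lesssim\varepsilon^2\delta^2 .$$
The formula for $\mathcal F_m$ then yields $\int_{X(t_0)}^\gamma(a^2+N)\lesssim\varepsilon^2\delta^2$. Hence $v$ is close to $\pm\delta e^{-(m-X(t_0))}$ ahead of $X(t_0)$.

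To determine the sign, apply (3.3) on the line of slope $\varsigma$ through $(t_0,q(t_0))$, over $[t_0-L/\beta,t_0]$. At the first time this line is at distance $L$ ahead of $q$. By Lemma 3.4, $|v|\le C_\beta\delta e^{-L/4}$ there. The average of $v$ at $t_0$ is therefore at least
$$-C_\beta\delta e^{-L/4}-C\delta^2L/\beta .$$
Taking $L$ large and then $\delta$ small excludes the minus sign. ∎

### 4.2. Evolution on the Camassa–Holm time scale

**Proposition 4.3.** *Let $(t_0,m_0)$ be a late front of height $\delta$ and defect at most $2\tau$. There is $t_1\ge t_0+1/\varepsilon$ such that a flank of height $\delta$ persists on $[t_0,t_1]$, and there is a front $(t_1,m_1)$ of height $\delta_1\ge(1-o_\tau)\delta$ with*
$$\int_{m_1}^\gamma a^2(t_1)\le\int_{m_0}^\gamma a^2(t_0)+C\tau_1\delta^2.\tag{4.1}$$
*Either $\delta_1\ge1.01\,\delta$, or this front is a peak. If $\delta_1\le(1+3\nu_1)\delta$, then throughout $[t_0,t_1]$*
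$$\|v-\delta e^{-|\xi|}\|_{H^1(y-1/4,\gamma)}\le\tfrac12\nu\delta.\tag{4.2}$$

*Proof.* We use the clock $ds=Z\,dt/\delta$ for $0\le s\le T$. We argue by continuity, assuming that the flank persists up to the current time.

Since $\dot y\ge\varsigma$, the bound $Z\lesssim\varepsilon\delta$ follows from Lemma 3.2(c) during the first $1/\varepsilon$ units of time. Afterwards it follows from Lemma 3.2(d), with a constant independent of $C_*$. The clock reaches $T/2$ only after time $1/\varepsilon$.

Write $v=\delta V(\psi)$ with $\psi=\Psi/\delta^2$. By (2.5), $V^2$ is $(1+C\varepsilon)$-Lipschitz. Hence $V\ge\kappa$ for $\frac14\le\psi\le1.7$, and this window has bounded length. By Lemma 3.2(b), $\int N\lesssim\varepsilon\delta^2$ over it. On any subinterval,
$$\delta^{-2}\int a^2=[\psi-V^2]+O(\varepsilon),\qquad \delta^{-2}\int\bar a^2=[\psi+V^2]+O(\varepsilon).\tag{4.3}$$

*Step 1: the region ahead.* Apply Lemma 3.5 with $c=\varsigma+\delta/2$. Lemma 3.2(b) gives $\delta\mathfrak n^2\lesssim\varepsilon\delta Z$. With (3.13) we obtain
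$$\int_{m<\gamma}\Theta a^2\le\int_{m_0}^\gamma a^2(t_0)+C(\sqrt\varepsilon+\varepsilon T)\delta^2,\qquad \int_0^T\!\!\int\Theta'\alpha^2\,dm\,ds\lesssim\tau\delta^2.\tag{4.4}$$
In particular $V^2=\psi+O(\tau)$ for $\psi\le\frac12$.

*Step 2: the opposite family.* For $\xi\ge\frac12$, the flux of $\varsigma(e-\varsigma\rho)$ relative to $\dot y$ is at most $-N+C(Z^2+\delta^2Z+Ze)$. Testing with an increasing function of $\xi$ gives, for each fixed $L$,
$$\iint_{1\le\xi\le L}N\,dm\,dt\le C_L\,\varepsilon T\delta^2 .$$

Next multiply the second equation of (2.3) by $(1.7-\psi)_+^2$, cut off on $2\le\xi\le3$. We have
$$D_-\Psi=\tfrac12\sigma\big(R^2+(u+\sigma\theta)^2\big)+uY .\tag{4.5}$$
The derivative of the multiplier thus controls $(1+R^2/\delta^2)S^2$. By Young's inequality, the source terms leave an error $O(Z^2)$. The boundary terms are $O(\varepsilon\delta^2)$. Recovering $w$ from $w_m$, we get
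$$\iint_{\psi\le1.6,\ \xi\le2}\Big(1+\frac{R^2}{\delta^2}\Big)N\,dm\,dt\lesssim\varepsilon T\delta^2 .\tag{4.6}$$

*Step 3: monotonicity.* The definitions of $A$ and $B$ give the exact relation
$$-2(AB)_m=\tfrac12(v^2+v_m^2)(A-B)+vv_m(A+B).$$
For $f$ supported in $(\frac14,1.6)$, (2.4) gives
$$\frac d{dt}\int f(\psi)\,ve=\int f(\psi)\big(eD_+v+v_m(uY-\sigma N)\big).$$
By (2.5) and (2.7), the right side equals $-2\int f(\psi)(AB)_m$, up to $O(\sqrt\varepsilon\,\delta^2Z)$ and $O(\int f|R|N)$. Using (4.6) for the last term, we obtain
$$\Big[\int fV\,d\psi\Big]_{s_1}^{s_2}=\int_{s_1}^{s_2}\!\!\int(-f')\frac{2AB}{\delta^2Z}\,d\psi\,ds+O(\sqrt\varepsilon\,T).\tag{4.7}$$

Let $f$ increase from $0$ to $1$ on $[\frac14,\frac12]$ and be nonincreasing afterwards. Since $A\lesssim Z$, the increasing part contributes $O(\tau)$ by (4.4). It follows that
$$\int_0^{\psi_0}V\,d\psi\ \text{ is nondecreasing in time up to }o_\tau,\qquad\text{for each }\psi_0\le1.5.\tag{4.8}$$
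At $s=0$, $V$ is within $o_\tau$ of its upper bound $\sqrt\psi$ on $[0,1]$. By (4.8) this remains true, and (4.3) closes the continuity argument.

*Step 4: a good time.* By (4.4), (4.7) and Step 2, there is a time $t_1$, with $s\in[T/2,T]$, at which
$$\int_{1/2}^{3/2}AB\,d\psi\lesssim\frac{\delta^2Z}T,\qquad \int\Theta'\alpha^2\lesssim\frac{\delta^2}T,\qquad \int_{\psi\le1.6,\ \xi\le L}N\le\tau\delta Z .$$
Here $L=L(\tau)$ is large. Consider $\int a^2$ between $\psi=\frac12$ and a variable endpoint.

If it stays below $\tau_1\delta^2$ up to $\psi=1.4$, let $m_1$ be the point $\psi=1.4$. Then $\delta_1\ge1.01\,\delta$.

Otherwise it reaches $\tau_1\delta^2$ at some $\psi_*\le1.4$, and $B\gtrsim\tau_1\delta^2$ for $\psi\in[\psi_*,\psi_*+\tau_1]$. This interval contains a point $m_1$ with $A(m_1)\lesssim Z/(T\tau_1^2)$. Since $Z\lesssim\delta^2+A(m_1)$, we get $Z\lesssim\delta^2$ and $A(m_1)\le\tau_1\delta^2$. By (4.3), $\psi(m_1)\ge1-o_\tau$, so $\delta_1\ge(1-o_\tau)\delta$. Lemma 3.2(b) gives $\int_{y+L}^\gamma N\lesssim\tau\delta^3$. Thus $m_1$ is a peak unless $\delta_1\ge1.01\,\delta$.

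In both cases $B(m_1)\lesssim\tau_1\delta^2$. Since $1-\Theta\lesssim g(y,\cdot)$, (4.4) gives (4.1).

Finally suppose that $\delta_1\le(1+3\nu_1)\delta$. At $t_1$, $V^2$ is within $O(\nu_1)$ of $\min(\psi,2-\psi)$ on $[0,1.5]$. At all times it is bounded below by this function minus $o_\tau$. By (4.8) and the Lipschitz bound, $V^2$ is uniformly close to this function at all intermediate times. Now (4.3) gives (4.2). ∎

## 5. Asymptotic stability results

### 5.1. A Lyapunov inequality near a peakon

The errors in Proposition 4.3 would accumulate if it were iterated indefinitely. The next statement has no restriction on the length of the time interval.

**Proposition 5.1.** *Suppose that on a late interval $[t_0,t_1]$ there is a flank of height $\delta$ with $\|v-\delta e^{-|\xi|}\|_{H^1(y-1/4,\gamma)}\le\nu\delta$. Suppose also that at $t_0$ and $t_1$ there are peaks near $y$, of heights $\delta$ and $\delta_1$ and defects at most $2\tau$. Then $\delta_1\ge(1-o_\tau)\delta$, (4.1) holds, and the quantity $\mathcal D$ defined below satisfies $\int_{t_0}^{t_1}\mathcal D\lesssim\delta^3$.*

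*Proof.* Let $\chi_i(\xi)$ be a cutoff equal to $1$ for $|\xi|\le ir$ and to $0$ for $|\xi|\ge(i+1)r$. Let $I=\{-2r\le\xi\le-r\}$, and write $g=g(y,\cdot)$ inside integrals. Put
$$\mathcal R=b+\sigma\alpha=u+\sigma\theta-R,\qquad \mathcal S=b-\sigma\alpha=w-S,\qquad \mathsf n=|R|+\delta,$$
$$Q=\frac{G(\chi_6\alpha b)}{2c},\qquad \Delta_0=Q-2\mu\theta,\qquad \Delta_1=Q-\mu\alpha=\Delta_0+\mu\bar\alpha,$$
$$\Lambda=\mathcal S-\frac Q{\sigma+c}=z-\frac{\Delta_1}{\sigma+c}.$$
On a peakon, $\Lambda$ and $\Delta_1$ vanish near the crest. Define $c(t)=\varsigma+\frac\delta2+O(\nu\delta)$ by
$$\int_Ie^{-\xi}\Delta_0=0 .$$
This equation has a unique such root, since $\partial_c\Delta_0\approx-4c\theta$.

We locate the crest by
$$U=\int_m^\infty\chi_4\mathcal R^2,\qquad \bar U=\int_{-\infty}^m\chi_4\bar{\mathcal R}^2,\qquad X=\bar U-U .$$
On $|\xi|\le4r$ we have $X_m\gtrsim\delta^2$, and $X$ vanishes at a single point $m_*=y+O(\nu^2)$. Let $(\alpha_*,\mathcal R_*,U_*)$ be $(\alpha,\mathcal R,U)$ for $m>m_*$ and the mirror triple for $m<m_*$. Near the crest, $\|\alpha_*\|_{L^2}+\|\mathcal R_*\|_{L^2}\lesssim\nu\delta$.

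Let $\ell_I$ be the mean of $\ell$ on $I$. The dissipation consists of
$$\begin{aligned}&D_1=\delta^2\!\int_{\xi<-r}\!g\bar\alpha^2, && D_2=\delta^{-2}\!\int\chi_3|X|(U+\bar U)\mathcal R_*^2, && D_3=\delta^{-2}\!\int\chi_5\mathsf n^2\Lambda^2,\\ &D_4=\frac{\delta^2}{\sqrt\varepsilon}\int_{\xi<-r}\!g(\ell^2+k^2), && D_5=\int\Theta'(z^2+Z\alpha^2), && D_6=\delta^2\Big(\sqrt{\delta^4+\ell_I^2}-\delta^2\Big).\end{aligned}$$
Set
$$\mathcal D_0=D_1+\dots+D_5+C_\delta\mathfrak g,\qquad \mathcal D=\mathcal D_0+D_6,$$
$$\mathcal A=\int_{\xi<-r}g(\bar\alpha^2+\ell^2+k^2),\qquad \mathfrak d=\mathcal D_0^{1/2}+|\ell_I|+\mathcal A .$$
The quantity $\mathcal A$ measures everything behind the peakon, and it need not be small compared with $\delta^2$.

From (2.6), (3.12), $|\ell_I|\lesssim\sqrt\varepsilon\delta$ and $D_6\simeq\min(\ell_I^2,\delta^2|\ell_I|)$, we obtain
$$\begin{gathered}\mathcal A\lesssim Z\lesssim\min(\delta^2+\mathcal A,\varepsilon\delta),\qquad |\dot y-c|\lesssim\nu\delta+\mathcal A/\delta,\\ \delta^2\mathcal A\lesssim\mathcal D_0,\qquad \delta\mathfrak d^2\lesssim\sqrt\varepsilon\,\mathcal D .\end{gathered}\tag{5.1}$$

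*Step 1: estimates at fixed time.* Unmarked norms are $L^2$ norms on $|\xi|\le5r$. Let $\mathfrak n_0$ be the norm of $(\ell,k,\pi_m)$ in $L^2(\xi>-5r;\,g\,dm)$, and put $\mathfrak s=\nu\mathcal D_0^{1/2}+\delta\mathfrak n_0$. In this step, constants in front of $U$, $\bar U$ and $D_2$ do not depend on $r$.

We have $U\lesssim\mathfrak s$ at $\xi=3r$. Between $m_*$ and this point, $X\ge U(m_*)-U$ and $U_m=-\mathcal R^2$. Hence
$$\int U^2dm\lesssim\delta^{-2}\int U^2dX\lesssim D_2+\mathfrak s^2,\qquad \delta^{-2}U(m_*)^3\lesssim D_2+\mathfrak s^2 .$$
Together with the mirror bounds, this gives
$$\|U_*\|^2+\delta^{-2}\int\chi_3(U+\bar U)^2\mathcal R_*^2\lesssim D_2+\mathfrak s^2.\tag{5.2}$$
Since $\alpha^2\lesssim\mathcal R^2+z^2$, (3.5) gives
$$|Q|\lesssim U+\mathfrak s,\qquad |h^2\Gamma-Q|\lesssim\int_{\xi>6r}g\alpha^2+\delta\mathfrak n_0\lesssim\mathfrak s.\tag{5.3}$$

A direct calculation shows that
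$$(h^{-2}-\partial_m)\Delta_0=\tfrac12\bar\alpha^2-2\mu\bar\alpha/h^2+\alpha z/(2c).\tag{5.4}$$
The function $\Delta_0$ vanishes somewhere in $I$. Integrate (5.4) from this point and put $M=\|\mu\alpha_*\|$. Beyond $m_*$ use $2\mu\theta=Q-\Delta_0$ and $\int|\bar\alpha|\lesssim r\delta$. We get
$$|\Delta_0|\lesssim\bar U+M+\mathcal D_0^{1/2}+\delta\mathfrak n_0,\qquad \delta|\mu|\lesssim U+\bar U+M+\mathcal D_0^{1/2}+\delta\mathfrak n_0 .$$
By (5.2), $M^2\lesssim\mathcal D_0+\delta^2\mathfrak n_0^2+\nu^2M^2$. Using the two expressions for $\Delta_1$ on the two sides of $m_*$, we conclude that
$$M+\|\Delta_1\|+\|z\|\lesssim\mathcal D_0^{1/2}+\delta\mathfrak n_0.\tag{5.5}$$

For the pressure, the mirror forms of (3.5) and (2.6) give
$$\Big(\int_{\xi<-r}g(\pi^2+\pi_m^2)\Big)^{1/2}\lesssim|\pi(y-r)|+\varepsilon\mathcal A^{1/2}.\tag{5.6}$$
Adding (3.5) to its mirror form gives
$$2\pi=\Delta_0+(h^2\Gamma-Q)+h^2\bar\Gamma .$$
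On $I$, (3.5) and (5.6) imply $|\bar\Gamma|\lesssim\mathcal A+\delta\mathcal A^{1/2}+\varepsilon|\pi(y-r)|$. Thus $|\pi|\lesssim\mathcal D_0^{1/2}+\mathcal A+\delta\mathfrak n_0$ on $I$.

We propagate this bound by $\pi+h^2\pi_m=\Delta_1+(h^2\Gamma-Q)$ near the crest, and by (3.5) and (2.6) further right. We recover $\ell$ from $\ell+h^2\ell_m=z$. Absorbing $\delta\mathfrak n_0$, we arrive at
$$\begin{gathered}\mathfrak n_0\lesssim\mathfrak d,\qquad \|\pi\|+\|\pi_m\|\lesssim\mathcal D_0^{1/2}+\mathcal A+\delta\mathfrak d,\\ |\bar\Gamma|\lesssim\bar U+\mathcal A+(D_1+D_4)^{1/2}+\mathfrak s\qquad(|\xi|\le5r).\end{gathered}\tag{5.7}$$

*Step 2: the equations for $Q$, $c$ and $\Lambda$.* By (3.4),
$$D(\alpha b)=-\tfrac12(z^2-\mu\alpha^2)_m+\tfrac12\alpha^2\theta-\alpha\Gamma .$$
Apply $G$, and replace $h^2\Gamma$ by $Q$ using (5.3). Use also
$$\tfrac12\mu\alpha^2=-\tfrac12\mu\alpha\bar\alpha+\theta(Q-\Delta_1),\qquad \theta Q=G\Big(\frac{\chi_6\theta\alpha b}{2c}-\frac{h_mQ}{h^2}\Big).$$
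The terms that do not vanish on a peakon cancel, because $h_m+\theta-\alpha=0$. Since $\|\mu\alpha\bar\alpha\|_{L^1}\lesssim\delta M$, what remains is
$$2c\,DQ=\tfrac12(z^2+\mu\alpha\bar\alpha)+\theta\Delta_1+O(\delta\mathfrak d+\delta^2|\dot c|).\tag{5.8}$$
Differentiating the equation for $c$ and using (5.4) and (5.8), we obtain $|\dot c|\lesssim\min(\mathfrak d,\varepsilon)$.

Next, (3.4) gives $D_-\mathcal S=\alpha(b-w)/(2\sigma)-\Gamma$. Therefore, for $|\xi|\le6r$,
$$D_-\Lambda=\frac1{2\sigma}\Big(-\frac{h_m\Delta_1}{\sigma+c}-\alpha\ell+\frac{c-\sigma}c\alpha z\Big)+\frac Q{h^2}-\Gamma-D\Big(\frac Q{\sigma+c}\Big).$$
Write $\partial_t\Lambda^2-\partial_m(\sigma\Lambda^2)=\Lambda\mathcal N$, where $\mathcal N=2D_-\Lambda-\sigma_m\Lambda$. As a polynomial in $S$, $\mathcal N$ has no quadratic term. Indeed, at top order $\alpha=h_m=S/2\sigma$, $z=-(c+\sigma)\alpha$ and $\Lambda=-2\sigma\alpha$, so that $2D_-\Lambda=-\alpha^2=\sigma_m\Lambda$.

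Where $|S|\gg\mathsf n$ we have $|S|\simeq|\Lambda|$, and the local part of $\mathcal N$ is $O(\mathsf n|\Lambda|)$. Elsewhere $|h_m|+|z|\lesssim\mathsf n$. In both cases
$$|\mathcal N|\lesssim\mathsf n\big(|\Lambda|+|\Delta_1|+|\ell|+|\mu\alpha_*|\big)+\delta\mathfrak d+\nu\mathcal D_0^{1/2}.\tag{5.9}$$
On the left edge $-6r\le\xi\le-5r$, we bound $\ell$, $k$ and $\pi_m$ by $D_4$ and (5.6). This adds only $\varepsilon^{1/4}\mathcal D_0^{1/2}$ to the error.

Below, $P_1\preceq P_2$ means
$$\int_{t_0}^{t_1}P_1\le\int_{t_0}^{t_1}P_2+o_\tau\delta^3+C\nu\int_{t_0}^{t_1}\mathcal D .$$
In Steps 3 to 5, the functionals that are differentiated have endpoint values $o_\tau\delta^3$, after the stated normalizations. This follows from Definition 4.1 and $z^2\lesssim N+\delta^2e$.

*Step 3: the waves ahead and the opposite family.* In Lemma 3.5 we have $\mathfrak n\lesssim\mathfrak d$. Its first inequality, multiplied by $\delta$, gives $Z\int\Theta'\alpha^2\preceq0$. Since
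$$\int\Theta'\alpha^2\lesssim\min(\nu\mathcal D_0^{1/2},\nu^2\delta^2),\tag{5.10}$$
we have $\mathfrak n\int\Theta'\alpha^2\lesssim\nu\mathcal D$. The second inequality then gives
$$D_5\preceq0.\tag{5.11}$$

Differentiate $-\varsigma\int\chi_5e^{-\Psi/\delta^2}\Lambda^2$. By (4.5), the exponential factor produces $\kappa D_3$. The left edge of $\chi_5$ has the favorable sign, and the right edge costs $CD_5+C\nu\mathcal D$. By (5.9) and Step 1, the source costs at most
$$C\delta D_3+CD_3^{1/2}(\delta\mathfrak d+\nu\mathcal D_0^{1/2}).$$
Thus
$$D_3\preceq CD_5.\tag{5.12}$$

*Step 4: the waves behind.* For $\mathfrak a=\frac12(\ell^2+k^2-\mu\bar\alpha^2)$, (3.9) yields
$$D\mathfrak a+\big(\ell\pi-c(\ell^2+k^2)-\mu\bar\alpha k\big)_m=\dot c\,(kh_m-\theta\ell-c\bar\alpha^2).$$
Test this with $-\varsigma g$, cut off to $\xi\le-2r$. By (5.6), the derivative of the resulting integral is at least
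$$\kappa\int_{\xi<-r}g(\ell^2+k^2)-C(\varepsilon\mathcal A+\mathfrak d^2).$$
Multiplication by $\delta^2/\sqrt\varepsilon$ gives
$$D_4\preceq0.\tag{5.13}$$

By (3.4) and Step 1,
$$\dot\ell_I=-(2\varsigma+O(\varepsilon))\ell_I+O(\mathcal D_0^{1/2}+\mathcal A).$$
Since $|\partial D_6/\partial\ell_I|\lesssim\min(D_6^{1/2},\delta^2)$, differentiating $-\varsigma D_6$ gives
$$D_6\preceq C\mathcal D_0.\tag{5.14}$$

*Step 5: the crest.* By (3.4), $D_+\mathcal R=\alpha\theta-\frac12\alpha^2-\Gamma+\alpha S/(2\sigma)$. Substituting $\alpha=(\mathcal R-\mathcal S)/2\sigma$, we obtain near the crest
$$\partial_t\mathcal R^2+\partial_m(\sigma\mathcal R^2)=\tfrac\delta2(1+O(r))\mathcal R^2+O\big(|\mathcal R|(\mathsf n|\mathcal S|+\mathcal S^2+|\Gamma|)\big).$$
The mirror law has the opposite sign on the right. In these laws,
$$\mathcal S=\Lambda+\frac Q{\sigma+c},\qquad \bar{\mathcal S}=2\ell-\Lambda-\frac{\Delta_0}{\sigma+c}.$$
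Integrate both laws in $m$. Step 1 and $\int\chi_4(|\mathcal R|+|\bar{\mathcal R}|)\lesssim r\delta$ give
$$D_+X=-\tfrac\delta2(1+O(r))(U+\bar U)+O\big(\delta(\mathcal A+\mathcal D_0^{1/2}+\delta\mathfrak d+D_3)\big).$$

Now differentiate $\delta^{-3}\int\chi_3X|X|\mathcal R_*^2$. Since $|X|\le U+\bar U$, the principal terms give at most $-(\frac12-O(r))D_2$. The other terms are bounded as follows.

- The error in $D_+X$ costs $C\nu\mathcal D$, because $\int\chi_3|X|\mathcal R_*^2\lesssim\min(\nu\delta^2D_2^{1/2},\nu^2\delta^4)$.
- The parts $U_*$ of $\Gamma$ and $\bar\Gamma$ cost $O(r)D_2+C\nu\mathcal D$, by (5.2) and $|X|\lesssim r\delta^2$.
- The rest of $\Gamma$ and $\bar\Gamma$ costs $CD_2^{1/2}(D_1+D_4)^{1/2}+C\nu\mathcal D$, by (5.3) and (5.7).
- The terms with $\mathcal S$ or $\bar{\mathcal S}$ carry an additional factor $\delta$ and cost $C\nu\mathcal D$.
- The derivative of $\chi_3$ costs $C(D_1+D_4+D_5)+C\nu\mathcal D$.

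Hence
$$D_2\preceq C(D_1+D_4+D_5).\tag{5.15}$$

*Step 6: the height.* Choose $\lambda=\varsigma+\frac\delta2(1-\frac r2)$, so that $c-\lambda\simeq r\delta$ and $\lambda-\sigma\simeq r\delta$ on $I$. Put
$$J=\varsigma\int_I\mathcal F^\flat\,dm,\qquad \Lambda_0=\Lambda+\frac{\Delta_0}{\sigma+c}.$$
Then $z=\Lambda_0+(c-\sigma)\bar\alpha$, and the first three terms of (3.8) equal
$$\sigma(c-\sigma)^2\bar\alpha^2-c\Lambda_0^2-(c-\sigma)^2\bar\alpha\Lambda_0+\ell\Delta_0+\ell(h^2\Gamma-Q).$$
Together with the fourth term, the local coefficient of $\bar\alpha^2$ in $\varsigma D\mathcal F^\flat$ is
$$(1+O(\varepsilon))(c-\sigma)(\lambda-\sigma)\simeq r^2\delta^2 .$$
The nonlocal term $\frac12(c-\lambda)\varsigma\theta\,\bar G\bar\alpha^2$ is positive. These two terms control $D_1$.

By (5.4), $\|\Delta_0\|_{L^2(I)}\le O(r^2)\,\delta\|\bar\alpha\|_{L^2(I)}+C\delta\mathfrak d$. On $I$, $\ell$ is a multiple of $e^{-\xi}$ up to $O(\|z\|_{L^2(I)}+\delta\mathfrak d)$. The definition of $c$ therefore bounds $\int_I\ell\Delta_0$ by
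$$C\big(\|z\|_{L^2(I)}+\delta\mathfrak d\big)\|\Delta_0\|_{L^2(I)},$$
with $C$ independent of $r$. Both this term and $\int_I\Delta_0^2$ are absorbed for small $r$.

The term $\ell(h^2\Gamma-Q)$ costs $C\nu\mathcal D$, by (5.3) and (5.10). So do $\mathcal E^\flat$ and $(\dot y-c)\mathcal F^\flat_m$, by (5.1) and $|\bar K|\lesssim|\ell|+\sqrt{Z\mathcal A}$. We have proved
$$\dot J\ge\kappa D_1-CD_3-C\nu\mathcal D.\tag{5.16}$$

Combining (5.11)–(5.16) and absorbing $C\nu\mathcal D$ gives
$$\kappa\int_{t_0}^{t_1}\mathcal D\le J(t_1)-J(t_0)+o_\tau\delta^3 .$$
At a peak of height $\delta'$,
$$J/r=\text{const}+\tfrac23\delta'^3-2(\lambda-\varsigma)\delta'^2+o_\tau\delta^3 .$$
For $\delta'=(1+O(\nu))\delta$, this polynomial has derivative $\simeq r\delta^2$. Hence $\delta_1\ge(1-o_\tau)\delta$ and $\int\mathcal D\lesssim\delta^3$.

Finally, Lemma 3.5 and (5.1) show that $\mathcal T_{1-\varsigma}$ increases by $O(\delta^3)$ at most. With (3.13), this gives (4.1). ∎

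### 5.2. Extraction of a peakon

**Proposition 5.2.** *Suppose that $\limsup\Psi(t,(\varsigma+\beta)t)>0$ for some $\beta>0$. Then there are $c_\infty\ge\varsigma+\beta$ and a curve $y$ with $\dot y\to c_\infty$ such that the following hold.*

1. *The solution converges in $H^1_{loc}$ around $y$ to a translate of the peakon of speed $c_\infty$.*
2. *$\lim_{L\to\infty}\limsup_{t\to\infty}\int_{y+L}^\gamma e=0$.*
3. *$y-L(t)$ is a gap, for a suitable $L(t)\to\infty$.*

*Proof.* Proposition 4.2 provides a late front of height $\delta$ and defect at most $\tau$. Apply Proposition 4.3 once. Either the height increases by one percent, or we reach a peak of height $\delta'\ge(1-o_\tau)\delta$.

In the second case, continue to apply Proposition 4.3 as long as the heights stay below $(1+\nu_1)\delta'$. Each such step ends at a peak and satisfies (4.2). Proposition 5.1 then applies to the union of all these steps. It shows that the heights stay above $(1-o_\tau)\delta'$, and that $\int a^2$ grows by at most $C\tau_1\delta^2$ in total. Thus the defects stay below $2\tau$ and the iteration can continue.

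If the iteration stops, we have a front of height at least $(1+\nu_1/2)\delta$. Its defect is at most $\tau$, because $\tau_1\ll\nu_1\tau$, and we start again from it. All heights are $O(\varepsilon)$, so this happens only finitely often. Hence, for some $\delta$, the setting of Proposition 5.1 holds on a half-line and
$$\int^\infty\mathcal D\,dt<\infty .$$

Every late unit interval contains a time at which $\mathcal D=o(1)$. At such times Step 1 above shows that $\ell$, $k$ and $\alpha_*$ tend to zero in $L^2_{loc}$, and that $\mu(m_*)\to0$. The solution is then $o(1)$-close in $H^1_{loc}$ to the peakon of speed $c(t)$.

This closeness extends to all times. On unit intervals, the oscillation of $c$ and the local space-time $L^2$ norms of $Dh=k$ and $\ell$ tend to zero. With the continuity of $h$ and $u$, this gives locally uniform closeness. The energy flux through $|\xi|\simeq L$ over such an interval is $O(e^{-L/2})+o(1)$. The local energies therefore also converge to that of the peakon, which gives closeness in $H^1_{loc}$.

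In particular $Z(t,y)\lesssim\delta^2$ and $\dot y-c\to0$. Since $y<\gamma$, we have $\beta_\gamma\ge\delta/3$. Lemma 3.4 applies to $q=y+L_0$, with $L_0$ large and with $\delta/4$ in place of $\beta$, because $Z(t,q)\lesssim(e^{-L_0/2}+\tau)\delta^2$. This proves (2).

By (5.16), $J$ converges. By (2), $\varsigma J/r$ differs by a constant and $o(1)$ from the value of $\int(e-\lambda\rho)$ on the peakon of speed $c(t)$. This value is
$$2(c^2-2c\lambda)\,\omega+\eta^2\qquad\text{evaluated at }h=c^2 .$$
Its derivative in $c$ is $(c-\lambda)(4\omega+8c^2\theta)\ne0$. Hence $c(t)\to c_\infty$, and (1) follows. By (2) and the hypothesis, $c_\infty\ge\varsigma+\beta$.

For (3), let $L(t)$ grow so slowly that $\dot L\to0$, that the convergence in (1) holds on $|\xi|\le2L$, and that $e^{2L}D_1$ is integrable. The three conditions of Definition 3.1 follow. ∎

**Proof of Theorem 1.1.** Start from the gap $\gamma=2t$ for $\varsigma=1$, and from $\gamma=-t/2$ for $\varsigma=-1$. Apply Proposition 5.2 repeatedly, each time with the new gap, as long as its hypothesis holds for some $\beta>0$.

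A peakon of speed at least $\varsigma+\beta$ has energy $\gtrsim\beta^2$. For each $\beta$, the hypothesis therefore fails after finitely many steps. This resolves the regions
$$m>(1+\beta)t\qquad\text{and}\qquad-(1-\beta)t<m<-t/2 .$$
The reflection $(m,u)\mapsto(-m,-u)$ resolves their images, and (3.2) covers the remaining part of $\{||m|-t|>\beta t\}$. Distinct peakons are separated by gaps, so their distances tend to infinity.

To return to the variable $x$, note that
$$x(t,m)-m=x(0,0)+\int_0^tu(s,0)\,ds-\int_0^m\theta(t,\cdot)=O\big(\sqrt{1+t+|m|}\big),$$
because $u(s,0)^2\lesssim e^*(s,0)$ is integrable. The asymptotic speeds are thus the same in both variables, and the $H^1$ norms are equivalent. The profile $h_m=\mp\theta$, $u=c\theta$, with crest $h=c^2$, is $\varphi_c$. ∎

## Appendix

### A.1. Dissipative solutions are admissible

We use the renormalization method of [6], as applied to the Camassa–Holm equation in [18]. For the solutions of [12], $R$ and $S$ are locally bounded from below, since they equal $-h(u_x\pm h^{-3/2}h_x)$.

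Let $f_n(R)=R^2$ for $R\le n$ and $f_n(R)=2nR-n^2$ for $R\ge n$. Since $\sigma_m\in L^2$, the commutator lemma of [6] allows us to renormalize (2.2). Using $D_+h=S$, we get
$$\partial_t\big(h^{-1/4}f_n\big)+\partial_m\big(\sigma h^{-1/4}f_n\big)=h^{-1/4}\Big(f_n'F-\frac{nR(R-n)_+}{4h}-\frac{f_n'S^2}{8h}\Big).$$
The last two terms are bounded from above by a fixed locally integrable function. Testing with a cutoff bounds both of them in $L^1_{loc}$, uniformly in $n$. Thus $RS^2\in L^1_{loc}$, and symmetrically $R^2S\in L^1_{loc}$.

Letting $n\to\infty$ in the corresponding equation without the factor $h^{-1/4}$ gives (2.3) with $\mathfrak m_\pm\ge0$. The energy balance has source $-\frac14(\mathfrak m_++\mathfrak m_-)$, so the total mass is finite. This proves Corollary 1.2.

### A.2. The product rules

Let $K_\epsilon$ be the primitive of a mollifier in $m$. Differentiate
$$\iint K_\epsilon(m-m')R^2(m)S^2(m')\,dm\,dm',$$
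with spatial cutoffs, and use (2.3). This shows that $(R^2)^\epsilon S^2$ and $R^2(S^2)^\epsilon$ are bounded in $L^1_{loc}$.

The multipliers used in the paper are Lipschitz functions of cutoffs, of $h$ and $u$, and of primitives or $G$-primitives of linear or quadratic densities with no $RS$ term. They are bounded. Up to $\mathfrak m_\pm$ and integrable functions of time, they satisfy
$$|D_+f|\lesssim1+S^2,\qquad |D_-f|\lesssim1+R^2 .$$

*Linear densities.* Mollify (2.2) in $m$ and multiply by $f$. The commutator tends to zero in $L^1_{loc}$ by [6]. The products $R^\epsilon D_+f$ and $S^\epsilon D_-f$ are equi-integrable by the bound above. Hence the product rule holds for $fR$ and $fS$.

*Quadratic densities.* Let $f$ depend on a primitive of $R^2$ and on functions that are $H^1$ in $m$. Then $fR^2$ is an exact $m$-derivative plus linear densities. The product rule follows from the previous case and the chain rule in $BV$. The same holds for $S^2$. This covers (2.4), Lemma 3.3, (4.7), the laws for $\alpha b$ and $\Lambda^2$, and Step 5 of Proposition 5.1.

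*Crossing waves.* In (4.6) and (5.12), $S^2$ is multiplied by a nonincreasing function of $\Psi$. Split $\Psi$ into primitives of $R^2$ and $S^2$ and an $H^1$ part, and mollify the first primitive. The only new term is a multiple of
$$\big((\sigma R^2)^\epsilon+\sigma(R^2)^\epsilon\big)S^2,$$
and it has the favorable sign. Fatou's lemma gives the inequalities used there.
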